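\documentclass{amsart}
\usepackage{amsfonts, amsthm, amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\mbar}{\overline{\M}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\so}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hh}{\widehat h}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Cohomology of cotangent line bundles]
{Vanishing and concentration of cohomology for\\
universal cotangent line bundles on $\mbar_{g,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

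\begin{abstract}
We locate, in every genus, the cohomology of the line bundles
$\h^{-d}\otimes\bigotimes_i L_i^{d_i}$ on $\mbar_{g,n}$ for $d\ge1$.
It vanishes outside the top $O(\sum_i\sqrt{1+d_i})$ degrees.
This bound is independent of $g$ and has the optimal order.

We also prove an asymptotic Borel--Weil--Bott theorem: for high powers in large genus,
almost all of the cohomology lies in the single degree
$3g-3+n-\sum_i\lfloor\sqrt{1+12d_i/d}\rfloor$, provided that none of the square roots is an integer.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Write $\mbar_{g,n}$ for the stack of stable curves of genus $g$ with $n$ marked points, and
$N=3g-3+n$ for its dimension. It carries the determinant $\h$ of the Hodge bundle and the
cotangent lines $L_1,\dots,L_n$. We study the individual cohomology groups of
\begin{equation}\label{e:F}
 F:=\h^{-d}\otimes\bigotimes_{i=1}^nL_i^{d_i},\qquad d\ge1,\quad d_i\ge0 .
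\end{equation}

\begin{theorem}\label{t:van}
There is an absolute constant $C$ such that, for all $g,n$ and all $F$ as in \eqref{e:F},
\[
 H^j(\mbar_{g,n},F)=0\qquad\text{for}\quad j<N-C\sum_{i=1}^n\sqrt{1+d_i}.
\]
\end{theorem}

\noindent
Only the constant can be improved (Remark~\ref{r:sharp}). The next theorem says which of the
remaining degrees matters. Let $\kappa$ be the first kappa class, and put
\[
 \hh^j(F):=\limsup_{m\to\infty}\frac{h^j(\mbar_{g,n},F^{m})}{m^N/N!},\qquad
 \sigma(\theta):=\frac{\sin\pi\theta}{\pi\theta},\qquad
 c_0:=\int_0^1\frac{\sin^2\pi\sqrt t}{t}\,dt .
\]

\begin{theorem}\label{t:bwb}
Fix $n,d,d_1,\dots,d_n$ so that no $\theta_i:=\sqrt{1+12d_i/d}$ is an integer, and set
$j_0=N-\sum_i\lfloor\theta_i\rfloor$. As $g\to\infty$,
\[
 \hh^{j_0}(F)\sim e^{c_0}\prod_{i=1}^n|\sigma(\theta_i)|\cdot
 \Big(\frac d{12}\Big)^{N}\int_{\mbar_{g,n}}\kappa^N,
 \qquad
 \sum_{j\ne j_0}\hh^j(F)=o\big(\hh^{j_0}(F)\big).
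\]
The same holds if $\hh^{j_0}$ is defined with $\liminf$.
\end{theorem}

\vspace{10pt}

The Euler characteristics of these bundles are the basic invariants of the quantum $K$-theory
of a point \cite{L}. They were computed in genus zero by Lee \cite{L0} and in genus one by
Lee and Qu \cite{LQ}. In genus zero they are dimensions, since Pandharipande \cite{Pa} showed that
only $H^0$ survives; see also \cite[Appendix~A]{LQ}. In genus $g$ they are a priori alternating
sums of $3g-2+n$ terms. Theorem~\ref{t:van} bounds the number of terms independently of $g$.
Theorem~\ref{t:bwb} recovers, asymptotically, a single degree.

Vanishing theorems of Kodaira type have been used on $\mbar_{g,n}$ by Hacking \cite{Ha},
to prove rigidity, and by Eberhardt \cite{Eb}, in the quantization of three-dimensional gravity.
They require a class of one sign, whereas $c_1(F)$ is a difference of two nef classes.
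We know of no earlier result for such bundles that is uniform in the genus.

The degree $j_0$ has a representation-theoretic meaning. Under Virasoro uniformization
\cite{ADKP,BS}, the bundle $F$ corresponds to central charge $c=-2d$ and weights $h=d_i$.
On the $k$-th Fourier mode, the Kirillov form of the coadjoint orbit \cite{Wi} equals
\[
 2kh+\frac c{12}(k^3-k)=\frac{dk}6(\theta_i^2-k^2).
\]
Thus $\lfloor\theta_i\rfloor$ counts the modes of the exceptional sign, as the length of a Weyl
group element does in Bott's theorem. The proofs do not use this analogy.

Two limitations should be stated. The case $d=0$ is not treated, and Theorem~\ref{t:van} is false
there, as $H^0(\so)\neq0$. Also, in Theorem~\ref{t:bwb} the power $m$ tends to infinity before $g$ does.
We do not prove concentration for a fixed power.

\vspace{10pt}

Both theorems come from one curvature computation. The classes $\kappa$ and $c_1(L_i)$ are
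represented by the Weil--Petersson and Takhtajan--Zograf forms. We show that the second is very
degenerate relative to the first.

\begin{proposition}[See Propositions~\ref{p:decay} and~\ref{p:limit}]
At every point of every $\M_{g,n}$, the $r$-th largest eigenvalue of the form representing
$c_1(L_i)$, relative to the form representing $\kappa$, is at most $C/r^2$.
For fixed $n$ and $g\to\infty$, it tends to $1/r^2$ in Weil--Petersson probability.
\end{proposition}

The first assertion, inserted in the Bochner--Kodaira inequality, gives Theorem~\ref{t:van}.
Here we adapt the K\"ahler metric to the curvature, an idea that goes back to Girbau \cite{Gi}.
The second assertion and Demailly's Morse inequalities \cite{D1} give Theorem~\ref{t:bwb}.
The factor $\sigma(\theta)$ then appears as Euler's product $\prod_k(1-\theta^2/k^2)$.
At the level of intersection numbers this factor is already known, from the work of
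Mirzakhani and Petri on Weil--Petersson volumes \cite{M2,MP}.

\vspace{10pt}

Theorem~\ref{t:van} also applies to vector bundles. Let $\pi$ be the universal curve over $\mbar_g$,
$g\ge2$, and $\E_m=\pi_*\omega_\pi^{m}$ for $m\ge1$. Then $\E_1$ is the Hodge bundle and $\E_2$ is the
logarithmic cotangent bundle.

\begin{corollary}\label{c:vb}
For $d\ge1$ and $j<3g-3-C\sum_i\sqrt{1+m_i}$,
\[
 H^j(\mbar_g,\h^{-d}\otimes\E_{m_1}\otimes\dots\otimes\E_{m_n})=0 .
\]
\end{corollary}

\vspace{10pt}

Section~1 collects the results that we quote. Section~2 contains the spectral estimates and the
proofs of the statements above. A bound for a sum over stable graphs is deferred to Appendix~A.

\section{Preliminaries}

The ground field is $\mathbb C$. Forms and integrals on stacks are meant in the orbifold sense.
The letter $C$ denotes positive constants, absolute unless we say otherwise.

\subsection{Tautological classes}
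We refer to \cite{ACG}. Put $\lambda=c_1(\h)$ and $\psi_i=c_1(L_i)$, and let $\delta$ be the class of
the boundary $\Delta$. Let $\K$ be the Deligne self-pairing of $\omega_\pi(\sum x_i)$, and
$\kappa=c_1(\K)$. The class $\kappa$ is ample, $\lambda$ and the $\psi_i$ are nef, and
\begin{equation}\label{e:mum}
 12\lambda=\kappa+\delta-\sum_i\psi_i .
\end{equation}

A stable graph $\Gamma$, with vertex set $V$ and edge set $E$, has a gluing map
$\xi_\Gamma:\mbar_\Gamma=\prod_v\mbar_{g_v,n_v}\to\mbar_{g,n}$.
The pullback of $\K$ is the exterior product of the bundles $\K$ of the factors.
The normal bundle is the sum of the lines $(L_h\otimes L_{h'})^{-1}$ over the edges $e=\{h,h'\}$.
The self-intersection formula therefore gives
\begin{equation}\label{e:expd}
 e^{\delta}=\sum_\Gamma\frac1{|\Aut\Gamma|}\,\xi_{\Gamma*}
 \prod_{e\in E}\int_0^1e^{-t_e(\psi_h+\psi_{h'})}\,dt_e .
\end{equation}

\subsection{The Weil--Petersson and Takhtajan--Zograf forms}
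A point of $\M_{g,n}$ is a hyperbolic surface $\Sigma=G\backslash\HH$ with $n$ cusps.
A tangent vector is a harmonic Beltrami differential $\mu=y^2\overline{\phi}$, where $\phi$ is a
cusp form of weight $4$. When working at the $i$-th cusp, we place it at $\infty$ with stabilizer
$G_\infty=\Z$, and set $E_i(z)=\sum_{\gamma\in G_\infty\backslash G}(\im\gamma z)^2$.
Let $\omega_{WP}$ and $\omega_{TZ,i}$ be the $(1,1)$-forms of the Hermitian metrics
\[
 \|\mu\|^2=\int_\Sigma|\mu|^2\,dA,\qquad \|\mu\|_i^2=\int_\Sigma|\mu|^2E_i\,dA .
\]

\begin{theorem}[\cite{TZ,W1,W2}; see also \cite{Fr}]\label{t:metrics}
The bundles $\K$ and $L_i$ have continuous Hermitian metrics on $\mbar_{g,n}$ which are smooth on
$\M_{g,n}$, with Chern forms
\[
 \omega=\frac1{\pi^2}\,\omega_{WP},\qquad \omega_i=\frac43\,\omega_{TZ,i}.
\]
\end{theorem}

Let $T_i$ be the positive operator that expresses $\omega_i$ in terms of $\omega$.
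Write $\phi=\sum_{k\ge1}c_ke^{2\pi\sqrt{-1}kz}$ at the $i$-th cusp, and define the linear forms
$b_{i,k}(\mu)=\overline{c_k}\,\sqrt{2/(4\pi k)^3}$.
Unfolding $E_i$ gives
\begin{equation}\label{e:T}
 \langle T_i\mu,\mu\rangle=\frac{4\pi^2}3\int_{\HH/\Z}|\mu|^2\,dx\,dy
 =\frac{4\pi^2}3\sum_{k\ge1}\frac{24\,|c_k|^2}{(4\pi k)^5}
 =\sum_{k\ge1}\frac{|b_{i,k}(\mu)|^2}{k^2}.
\end{equation}
Petersson's formula \cite[Chapter~3]{Iw} computes the Gram matrix of these linear forms:
\begin{equation}\label{e:pet}
 \langle b_{i,k},b_{i',k'}\rangle=\delta_{ii'}\delta_{kk'}
 +2\pi\sum_{c>0}\frac{S_{ii'}(k,k';c)}c\,J_3\Big(\frac{4\pi\sqrt{kk'}}c\Big).
\end{equation}
Here $J_3$ is the Bessel function. The Kloosterman sum $S_{ii'}(k,k';c)$ has one term of modulus $1$
for each double coset with lower left entry $c$.

\subsection{Weil--Petersson volumes}
Put
\[
 v_{g,n}=\int_{\mbar_{g,n}}e^\kappa=\frac1{N!}\int_{\M_{g,n}}\omega^N,\qquad
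 V_{g,n}=(2\pi^2)^Nv_{g,n}.
\]
Let $V_{g,n}(\ell_1,\dots,\ell_n)$ be the volume for geodesic boundary lengths $\ell_i$.

\begin{theorem}[\cite{M2} Section~3, \cite{MZ} Theorem~1.2]\label{t:vol}
\hfill
\begin{enumerate}
\item $V_{g,n}(\ell_1,\dots,\ell_n)\le e^{\sum\ell_i/2}\,V_{g,n}$, and $V_{g,n}\le V_{g+1,n-2}$ for $n\ge4$.
\item There is a universal constant $c_1>0$ such that, for fixed $n$ and $g\to\infty$,
\[ V_{g,n}\sim c_1\,(2g-3+n)!\,(4\pi^2)^{2g-3+n}/\sqrt g . \]
\end{enumerate}
\end{theorem}

Set $\chi=2g-2+n$. Reducing to $n\le3$ by (1) and using Stirling's formula, we obtain
\begin{equation}\label{e:vol}
 C_n^{-1}\,\chi^{-1}(4\pi^2\chi/e)^\chi\le V_{g,n}\le C\,\chi^{-1}(4\pi^2\chi/e)^\chi
\end{equation}
for all $g,n$. Only the constant $C_n$ depends on $n$.

\subsection{Holomorphic Morse inequalities}\label{s:morse}
Let $D_1,\dots,D_s$ be Cartier divisors on a projective variety of dimension $N$.
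For a coherent sheaf $\mathcal F$, the number $h^q(\mathcal F(\sum m_jD_j))$ is
$O(|m|^{\dim\operatorname{Supp}\mathcal F})$. It therefore changes by $O(|m|^{N-1})$ when $\mathcal F$ is
replaced by a generically isomorphic sheaf, and in particular when one $m_j$ changes by $1$.
The functions $\hh^q$ extend to $\mathbb Q$-divisors by homogeneity, and pullback by a generically finite surjection
multiplies them by its degree. For these facts see \cite{Ku}.

\begin{theorem}[\cite{D1}]\label{t:dem}
Let $D$ be a divisor on a projective manifold of dimension $N$, and let $\Theta$ be a smooth closed
real $(1,1)$-form in its class. Then $\hh^q(D)$ is at most the integral of $|\Theta^N|$ over the set
where $\Theta$ has exactly $q$ negative eigenvalues.
\end{theorem}

\section{Cohomology of universal cotangent line bundles}

We first bound the spectrum of $T_i$ on all surfaces and deduce Theorem~\ref{t:van}.
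We then find its limit on typical surfaces and deduce Theorem~\ref{t:bwb}.

\subsection{Decay of the eigenvalues}
Call a primitive closed geodesic \emph{short} if its length $\ell$ is at most $1$. Its \emph{collar} is
the set of points at distance $\rho<w$ from it, where $\sinh w\,\sinh(\ell/2)=1$.
Note that $w>1$ and $e^{-w}\le\ell$.
The collars and the cusp regions $\{y>1/2\}/\Z$ are embedded and pairwise disjoint. Outside them, the
injectivity radius has an absolute lower bound \cite[Chapter~4]{Bu}.

Estimates of the following kind are well known; compare \cite{BW}.

\begin{lemma}\label{l:point}
Outside the collars, $|\mu|^2\le C\|\mu\|^2$. In a collar,
\[
 |\mu|^2\le C\|\mu\|^2\Big(1+\frac1{\ell\cosh^4\rho}\Big).
\]
For each collar there is one linear condition on $\mu$ under which the last term can be omitted.
\end{lemma}

\begin{proof}
Where the injectivity radius is bounded below, apply the mean value inequality to $\phi$.

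A collar is a cylinder with coordinate $\zeta=t+\sqrt{-1}\vartheta$, where $\vartheta\in\mathbb R/2\pi\Z$ and $|t|<X$.
Its metric is $r(t)|d\zeta|$, with
\[
 r(t)=\frac{\ell}{2\pi}\cosh\rho=\frac{\ell}{2\pi\cos(\ell t/2\pi)},\qquad
 1\le r(t)^{-1}\le X-|t|+C .
\]
Write $\phi=\sum_{k\in\Z}a_ke^{k\zeta}d\zeta^2$. Then $|\mu|=r^{-2}|\sum a_ke^{k\zeta}|$ and
\[
 \|\mu\|^2\ge2\pi\sum_k|a_k|^2\int_{-X}^Xe^{2kt}r^{-2}\,dt .
\]
Hence $|a_k|\le e^{-|k|(X-1)}\|\mu\|$ for $k\ne0$. For $|t|\le X-2$, these modes contribute at most
$C(X-|t|)^2e^{-(X-|t|)}\|\mu\|\le C\|\mu\|$ to $|\mu|$. For $|t|>X-2$, the injectivity radius is bounded below.

The mode $k=0$ contributes $a/\cosh^2\rho$ for a constant $a$, and
\[
 \|\mu\|^2\ge a^2\ell\int_{-1}^1\cosh^{-3}\rho\,d\rho\ge a^2\ell .
\]
This gives the stated bound, and the linear condition is $a_0=0$.
A cusp region is treated in the same way, and has no zero mode.
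\end{proof}

For an integer $K\ge1$, let $S_K=\{0<y<1/K\}/\Z$ in the coordinates of the $i$-th cusp.

\begin{lemma}\label{l:tail}
We have
\[
 \sum_{k>K}\frac{|b_{i,k}(\mu)|^2}{k^2}\le C\int_{S_K}|\mu|^2\,dx\,dy\le\frac CK\|\mu\|^2 .
\]
In particular $\|T_i\|\le C$.
\end{lemma}

\begin{proof}
For $k>K$, the interval $(0,1/K)$ carries at least half of $\int_0^\infty y^4e^{-4\pi ky}dy$.
This gives the first inequality.

The middle integral equals $\int_\Sigma|\mu|^2E_i^K\,dA$, where $E_i^K$ is the part of the series $E_i$ with
$\im\gamma z<1/K$. Let $Y\le1$. If $\im\gamma z>Y$, then the horoball $\gamma^{-1}\{y>1\}$ contains a unit disc
lying within distance $\log(1/Y)+2$ of $z$. The horoballs are disjoint, so a comparison of areas
shows that there are at most $C/Y$ such cosets. Summing over dyadic ranges gives $E_i^K\le C/K$.

Finally, $|b_{i,1}(\mu)|\le C\|\mu\|$ because $\{y>1\}/\Z$ embeds in $\Sigma$. Together with the case $K=1$, this bounds $\|T_i\|$.
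\end{proof}

\begin{proposition}\label{p:decay}
The eigenvalues $\tau_1\ge\tau_2\ge\cdots$ of $T_i$ satisfy $\tau_r\le C/r^2$.
\end{proposition}

\begin{proof}
Consider the lifts of all collars to $\HH$, modulo $\Z$. They embed disjointly in $\HH/\Z$.
The core of a lift is a semicircle, of radius $R$ say, and the top of the lift is at height $s=Re^w$.
Since $w>1$, the lift contains a hyperbolic unit disc lying between the heights $e^{-2}s$ and $s$.
The Euclidean area of this disc is a constant times $s^2$.

Fix $K\ge1$, and call a lift \emph{tall} if $s\ge1/K$. The discs of the tall lifts lie in
$\{y\ge e^{-2}/K\}/\Z$, which has hyperbolic area $e^2K$. The discs of the other lifts lie in $S_K$,
which has Euclidean area $1/K$. Therefore
\begin{equation}\label{e:pack}
 \#\{\text{tall lifts}\}\le CK,\qquad \sum_{\text{not tall}}s^2\le C/K .
\end{equation}

Let $W$ be the subspace cut out by $b_{i,1}=\dots=b_{i,K}=0$ and by the conditions of Lemma~\ref{l:point} for
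the collars that have a tall lift. Its codimension is at most $CK$.
For an orthonormal basis $(\mu_\alpha)$ of $W$, the sum $\sum_\alpha|\mu_\alpha(z)|^2$ is the maximum of $|\mu(z)|^2$ over
unit vectors $\mu\in W$. By \eqref{e:T} and the two lemmas,
\[
 \sum_\alpha\langle T_i\mu_\alpha,\mu_\alpha\rangle
 \le C\int_{S_K}\sum_\alpha|\mu_\alpha|^2\,dx\,dy
 \le\frac CK+C\sum_{\text{not tall}}\frac1\ell\int_{\HH}\frac{dx\,dy}{\cosh^4\rho}.
\]
For a semicircle centred at $0$ we have $\sinh\rho=\big||z|^2-R^2\big|/(2Ry)$.
So the last integral converges, and it is a constant times $R^2$.
Since $R^2/\ell=s^2e^{-2w}/\ell\le s^2$, the right side is at most $C/K$ by \eqref{e:pack}.

The $K$-th eigenvalue of the compression of $T_i$ to $W$ is thus at most $C/K^2$.
By the min-max principle, $\tau_r\le C/K^2$ for $r\ge K+\operatorname{codim}W$.
This proves the claim for $r$ beyond an absolute constant. For the remaining $r$, use $\|T_i\|\le C$.
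\end{proof}

\subsection{Vanishing}

\begin{proposition}\label{p:van}
Let $F$ be a line bundle on $\mbar_{g,n}$ such that, in the rational Picard group,
\[
 -c_1(F)=\nu+a\kappa+b\delta-\sum_ia_i\psi_i ,
\]
where $\nu$ is nef, $a>0$, $0\le b<1$ and $a_i\ge0$. Then $H^j(\mbar_{g,n},F)=0$ for
$N-j>C\sum_i\sqrt{a_i/a}$.
\end{proposition}

\begin{proof}
The class $\nu+\frac a2\kappa$ is ample. Choose a smooth metric on it with K\"ahler curvature form $\omega_0$.
Let $s$ be the canonical section of $\so(\Delta)$, with a smooth norm such that $\varrho:=-\log|s|^2\ge1$.
For small $\epsilon>0$,
\[
 \omega_P:=\omega_0-\epsilon\,dd^c\log\varrho\ \ge\ \tfrac12\omega_0+\epsilon\,d\log\varrho\wedge d^c\log\varrho ,
\]
so $\omega_P$ is a complete K\"ahler form on $\M_{g,n}$.

Combine the corresponding metric with those of Theorem~\ref{t:metrics}, and with the singular metric on
$\so(\Delta)$ in which $s$ has norm $1$. We get a metric $h$ on $F^{-1}$ over $\M_{g,n}$ with Chern form $\alpha-\beta$, where
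\[
 \alpha=\omega_P+\frac a2\,\omega,\qquad\beta=\sum_ia_i\omega_i .
\]
Near the boundary, a local frame of $F^{-1}$ has squared norm comparable to $|s|^{-2b}\varrho^{\epsilon}$.
This function is integrable and bounded away from zero.

We use the K\"ahler form $\Omega=\alpha+\beta$. It is complete. It has finite volume, because it extends to a closed positive current on
$\mbar_{g,n}$ \cite[Proposition~1.6]{BEGZ}.
Since $\Omega\ge\frac a2\omega+a_i\omega_i$, Proposition~\ref{p:decay} gives
\[
 \tr_\Omega(a_i\omega_i)\le\sum_r\frac{2a_i\tau_r}{a+2a_i\tau_r}
 \le\sum_{r\ge1}\min\Big(1,\frac{Ca_i}{ar^2}\Big)\le C\sqrt{a_i/a}.
\]
Put $q=N-j$. As $\alpha-\beta=\Omega-2\beta$, any $q$ eigenvalues of $\alpha-\beta$ relative to $\Omega$ have sum at least
$q-2\tr_\Omega\beta$. Under our hypothesis this is bounded below by a positive constant.
These sums are the eigenvalues of the curvature term in the Bochner--Kodaira formula for $(N,q)$-forms.
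Hence every $\bar\partial$-closed $F^{-1}$-valued $(N,q)$-form in $L^2(\Omega,h)$ is $\bar\partial$ of a form in $L^2(\Omega,h)$
\cite[VIII.4]{D2}. (To apply this on the orbifold, solve on the level three cover and average.)

Now let $f$ and $v$ be smooth $\bar\partial$-closed forms on $\mbar_{g,n}$, of types $(N,q)$ and $(0,j)$, with values in
$F^{-1}$ and $F$ respectively. The $L^2$ norm of an $(N,q)$-form decreases as the K\"ahler form increases,
and $\Omega\ge\frac12\omega_0$. So $f\in L^2$, and $f=\bar\partial u$ with $u\in L^2$.
The form $v$ is bounded with respect to $\Omega$ and the dual of $h$, so $v\in L^2$ as well.
By completeness there are compactly supported cutoff functions $\varphi_k\nearrow1$ with $\sup|d\varphi_k|_\Omega\to0$. Then
\[
 \Big|\int\varphi_k\,f\wedge v\Big|=\Big|\int\bar\partial\varphi_k\wedge u\wedge v\Big|\longrightarrow0 .
\]
The Serre pairing on $H^j(\mbar_{g,n},F)$ is therefore zero, and the group vanishes.
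\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:van}]
By \eqref{e:mum},
\[
 -c_1(F)=(d-1)\lambda+\frac\kappa{12}+\frac\delta{12}-\sum_i\Big(d_i+\frac1{12}\Big)\psi_i .
\]
Apply Proposition~\ref{p:van}, with $a_i/a=1+12d_i$.
\end{proof}

\begin{remark}\label{r:sharp}
Let $g=k_1+\dots+k_n$ with $k_i\ge1$, and put $d_i=k_i(k_i+1)/2$.
The determinant of the evaluation map $H^0(\omega)\to\bigoplus_i\omega|_{k_ix_i}$ is a nonzero section of
$\h^{-1}\otimes\bigotimes_iL_i^{d_i}$. For $n=1$ it is the Wronskian.
So there is cohomology $N\ge3g-2$ degrees below the top, while $\sum_i\sqrt{1+d_i}\le\sqrt2\,g$.
Neither the square root nor the linear growth in $n$ can be improved in Theorem~\ref{t:van}.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{c:vb}]
For $I\subset[n]$ with $|I|\ge2$, let $\Delta_I\cong\mbar_{g,I^c\cup\bullet}\times\mbar_{0,I\cup\bullet}$ be the divisor of rational tails,
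and put $m_I=\sum_{i\in I}m_i$. We claim that
\[
 P=\h^{-d}\otimes\bigotimes_iL_i^{d_i}\Big(-\sum_Ie_I\Delta_I\Big),\qquad 0\le d_i\le m_i,\quad0\le e_I\le m_I,
\]
has no cohomology in the stated range.

We use induction on $n$, and then on $\sum e_I$, starting from Theorem~\ref{t:van}.
The restriction $P|_{\Delta_I}$ is an exterior product. Its genus $g$ factor has the same form, with
$d_\bullet=e_I$ and $m_\bullet=m_I$. Since $\sqrt{1+m_I}\le\sum_{i\in I}\sqrt{1+m_i}$, the restriction has no cohomology in the range.
The sequence $0\to P(-\Delta_I)\to P\to P|_{\Delta_I}\to0$ completes the induction.

Take $d_i=m_i$ and $e_I=m_I$. Then $P$ is the pullback of $\h^{-d}\otimes\boxtimes_i\,\omega_\pi^{m_i}$ under the birational map from
$\mbar_{g,n}$ to the $n$-th fibre power of the universal curve. That fibre power has toric, hence rational, singularities.
So the derived pushforward of $P$ to $\mbar_g$ is $\h^{-d}\otimes\bigotimes_iR\pi_*\omega_\pi^{m_i}$.
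Finally, $R\pi_*\omega_\pi^m=\E_m$ for $m\ge2$, and $R\pi_*\omega_\pi\cong\E_1\oplus\so[-1]$, the splitting being given by $c_1(\omega_\pi)$.
\end{proof}

\subsection{The spectrum in large genus}
For real $\theta_1,\dots,\theta_n\ge0$, put $T=\sum_i\theta_i^2T_i$. Let $\M(q)\subset\M_{g,n}$ be the set where $T$ has exactly
$q$ eigenvalues greater than $1$, and define
\[
 I^q_{g,n}(\theta)=\frac1{N!}\int_{\M(q)}|\det(1-T)|\,\omega^N .
\]
This is continuous in $\theta$. Proposition~\ref{p:decay} gives
\begin{equation}\label{e:total}
 |\det(1-T)|\le e^{\tr T}\le e^{C\sum\theta_i^2},\qquad\text{so}\qquad
 \sum_qI^q_{g,n}(\theta)\le e^{C\sum\theta_i^2}\,v_{g,n}.
\end{equation}

Lift the cusp regions $\{y>1\}/\Z$ of $\Sigma$ to horoballs in $\HH$. Let $\Lambda(\Sigma)$ be the least distance between two distinct such horoballs.

\begin{lemma}\label{l:far}
For fixed $n$ and $g\to\infty$, we have $\Lambda\to\infty$ in Weil--Petersson probability.
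\end{lemma}

\begin{proof}
The arc realizing $\Lambda$ is simple, because the horoballs enlarged by $\Lambda/2$ have disjoint interiors.
A neighbourhood of this arc and of the cusp regions at its ends is a pair of pants.
So if $\Lambda\le\Lambda_0$ and $g\ge2$, then $\Sigma$ has a separating multicurve with at most two components,
each of length at most $2+2\Lambda_0$.

By Mirzakhani's integration formula \cite{M1} and Theorem~\ref{t:vol}(1), the expected number of such multicurves is at most
\[
 C(\Lambda_0)\sum_\Gamma\frac{\prod_vV_{g_v,n_v}}{V_{g,n}},
\]
where $\Gamma$ runs over the stable graphs with at least two vertices and at most two edges.
This tends to $0$ by Lemma~\ref{l:graphs}.
\end{proof}

\begin{proposition}\label{p:limit}
Fix $n$ and $\theta_i>0$, and let $g\to\infty$. The eigenvalues of $T$ converge in probability to the numbers
$\theta_i^2/k^2$ $(1\le i\le n,\ k\ge1)$, both sequences being listed in decreasing order.
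If no $\theta_i$ is an integer and $q_0=\sum_i\lfloor\theta_i\rfloor$, then
\[
 \frac{I^{q_0}_{g,n}(\theta)}{v_{g,n}}\longrightarrow\prod_i|\sigma(\theta_i)|,\qquad
 \sum_{q\ne q_0}\frac{I^q_{g,n}(\theta)}{v_{g,n}}\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
A double coset in \eqref{e:pet} corresponds to one of our horoballs, which appears in $\HH/\Z$ as a Euclidean disc of diameter
$c^{-2}\le e^{-\Lambda}$. These discs are disjoint and lie in a strip of area $e^{-\Lambda}$.
So the sum of $c^{-4}$ over all double cosets is at most $Ce^{-\Lambda}$. As $|J_3(x)|\le x^3$,
\[
 \langle b_{i,k},b_{i',k'}\rangle=\delta_{ii'}\delta_{kk'}+O\big((kk')^{3/2}e^{-\Lambda}\big).
\]

Let $T^{(K)}$ be obtained from $T$ by keeping the terms $k\le K$ in \eqref{e:T}. Its nonzero eigenvalues are those of
the Gram matrix of the forms $\theta_ib_{i,k}/k$ with $k\le K$. They tend to the $\theta_i^2/k^2$ as $\Lambda\to\infty$.
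By Lemma~\ref{l:tail}, $\|T-T^{(K)}\|\le C\sum\theta_i^2/K$ on every surface.
Hence each eigenvalue of $T$ has the asserted limit as $\Lambda\to\infty$, uniformly in $\Sigma$ and $g$.
Lemma~\ref{l:far} gives the first assertion.

By Proposition~\ref{p:decay} and Weyl's inequalities, the $r$-th eigenvalue of $T$ is at most $C(n,\theta)/r^2$. Dominated convergence now gives
\[
 \det(1-T)\longrightarrow\prod_i\prod_{k\ge1}\Big(1-\frac{\theta_i^2}{k^2}\Big)=\prod_i\sigma(\theta_i)
\]
as $\Lambda\to\infty$. If no $\theta_i$ is an integer, then $\Sigma\in\M(q_0)$ once $\Lambda$ is large.
The remaining surfaces contribute $o(v_{g,n})$, by \eqref{e:total} and Lemma~\ref{l:far}.
\end{proof}

\subsection{Concentration in one degree}

\begin{lemma}\label{l:morse}
Fix $g,n$. If $m\to\infty$ and $m_i/m\to\theta_i^2$, then
\[
 \limsup\ m^{-N}h^q\Big(\mbar_{g,n},\K^m\otimes\bigotimes_iL_i^{-m_i}\Big)\le2\,I^q_{g,n}(\theta).
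\]
Moreover,
$\int_{\mbar_{g,n}}e^{\kappa-\sum\theta_i^2\psi_i}=\sum_q(-1)^qI^q_{g,n}(\theta)$.
\end{lemma}

\begin{proof}
Put $\beta=\sum\theta_i^2\omega_i$. By Theorem~\ref{t:metrics}, $\omega$ and $\beta$ are closed positive currents with continuous potentials.
Their products therefore put no mass on the boundary, and they compute intersection numbers \cite{BT}.
This proves the last formula.

For the inequality, suppose first that the $\theta_i^2$ are rational, and put $D=\kappa-\sum\theta_i^2\psi_i$.
Pull everything back to a projective manifold $Y$ that is generically finite over $\mbar_{g,n}$, and choose a K\"ahler form $\omega_Y$.
Let $Z$ be a compact subset of the preimage of $\M_{g,n}$.
By Richberg's theorem \cite[I.5.21]{D2}, there are smooth K\"ahler forms $\omega'$ and $\beta'$ which are cohomologous to
$\omega+\omega_Y$ and $\beta+\omega_Y$, and equal to them on $Z$.
The form $\omega'-\beta'$ represents $D$. It equals $\omega-\beta$ on $Z$, and
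\[
 \int_{Y\setminus Z}|(\omega'-\beta')^N|\le\int_{Y\setminus Z}(\omega'+\beta')^N
 =\int_{Y\setminus Z}(\omega+\beta+2\omega_Y)^N .
\]
The right side tends to $0$ as $Z$ exhausts the preimage of $\M_{g,n}$.

Apply Theorem~\ref{t:dem} on $Y$, and divide by the degree of $Y$ over the coarse moduli space.
On the coarse space this gives $\hh^q(D)\le2\,N!\,I^q_{g,n}(\theta)$, where the factor $2$ allows for a generic stabilizer.

The pushforward of $\K^m\otimes\bigotimes L_i^{-m_i}$ to the coarse space is one of finitely many sheaves of rank at most one,
twisted by those powers of $\K$ and the $L_i$ that descend.
The general case now follows from Section~\ref{s:morse}, by approximating the $\theta_i^2$ with rational numbers and using the continuity of $I^q_{g,n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bwb}]
Take $g\ge3$. By \eqref{e:mum},
\[
 -c_1(F)=\frac d{12}D,\qquad D:=\kappa+\delta-\sum_i\theta_i^2\psi_i .
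\]
Serre duality gives $\hh^{N-q}(F)=(d/12)^N\hh^q(D)$. Let $q_0=\sum\lfloor\theta_i\rfloor$.
By asymptotic Riemann--Roch, it suffices to prove
\begin{equation}\label{e:goal}
 \sum_{q\ne q_0}\frac{\hh^q(D)}{N!}=o(v_{g,n}),\qquad
 \frac1{v_{g,n}}\int_{\mbar_{g,n}}e^D\longrightarrow e^{c_0}\prod_i\sigma(\theta_i).
\end{equation}

The term $\delta$ is handled on the boundary strata. Given a stable graph $\Gamma$ and $t\in[0,1]^E$,
assign the parameter $\theta_i$ to the $i$-th leg and $\sqrt{t_e}$ to both halves of the edge $e$.
Let $\theta_v$ be the list of parameters at the vertex $v$, and put
\[
 I_\Gamma^q=\int_{[0,1]^E}\ \sum_{\sum q_v=q}\ \prod_vI^{q_v}_{g_v,n_v}(\theta_v)\,dt .
\]
Formula \eqref{e:expd} and Lemma~\ref{l:morse} give
\begin{equation}\label{e:chi}
 \int_{\mbar_{g,n}}e^D=\sum_\Gamma\frac1{|\Aut\Gamma|}\sum_q(-1)^qI^q_\Gamma .
\end{equation}

We claim that, for each $q$,
\begin{equation}\label{e:hq}
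 \frac{\hh^q(D)}{N!}\le\sum_\Gamma\frac{2\cdot4^{|E|}}{|\Aut\Gamma|}\,I^q_\Gamma .
\end{equation}
\'Etale locally, $\so(m\Delta)$ is generated by the monomials $\prod z_e^{-m_e}$ with $0\le m_e\le m$, where the $z_e$ are the smoothing parameters of the nodes.
Filter it by $\sum m_e$. The graded pieces are indexed by isomorphism classes of graphs $\Gamma$ with edge labels $1\le m_e\le m$.
For sufficiently divisible $m$, the cohomology of the corresponding piece of $\so(mD)$ is a direct summand of
\[
 H^q\Big(\mbar_\Gamma,\ \K^m\otimes\bigotimes_iL_i^{-m\theta_i^2}\otimes\bigotimes_e(L_h\otimes L_{h'})^{-m_e}\Big).
\]
This space has dimension $O(m^{N-|E|})$, so labellings with a repeated value are negligible.
Any other labelling has at most $2^{|E|}$ automorphisms, so its isomorphism class contains at least $|\Aut\Gamma|/2^{|E|}$ labellings.
Apply the K\"unneth formula and Lemma~\ref{l:morse}, which costs a factor $2^{|V|}\le2^{|E|+1}$.
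Fatou's lemma, in the variables $t_e=m_e/m$, then gives \eqref{e:hq}.

By \eqref{e:total},
\begin{equation}\label{e:dom}
 \frac1{v_{g,n}}\sum_qI^q_\Gamma\le e^{C\sum\theta_i^2}\,C^{|E|}\,\frac{\prod_vV_{g_v,n_v}}{V_{g,n}} .
\end{equation}
Lemma~\ref{l:graphs} thus shows that the graphs with two or more vertices contribute $o(v_{g,n})$, both to \eqref{e:chi} and to the sum of
\eqref{e:hq} over all $q$.

There remain the graphs $\Gamma_r$ with one vertex and $r$ loops, for which $|\Aut\Gamma_r|=2^rr!$.
By \eqref{e:vol} and \eqref{e:dom}, their contributions divided by $v_{g,n}$ are $O(C^r/r!)$, uniformly in $g$.
So we may take the limit for each $r$ separately.
Theorem~\ref{t:vol}(2) gives $v_{g-r,n+2r}/v_{g,n}\to(2\pi^2)^r$.
The extra parameters satisfy $\lfloor\sqrt{t_e}\rfloor=0$ for almost all $t$, so they do not change $q_0$.
By Proposition~\ref{p:limit} and dominated convergence,
\[
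 \sum_{q\ne q_0}\frac{I^q_{\Gamma_r}}{v_{g,n}}\longrightarrow0,\qquad
 (-1)^{q_0}\frac{I^{q_0}_{\Gamma_r}}{v_{g,n}}\longrightarrow
 \Big(2\pi^2\int_0^1\sigma(\sqrt t)^2\,dt\Big)^r\prod_i\sigma(\theta_i).
\]
The expression in parentheses equals $2c_0$. Summing over $r$ proves \eqref{e:goal}.
\end{proof}

\appendix

\section{A bound for sums over stable graphs}

Sums of this kind with a bounded number of edges are estimated in \cite{M2,MP}.
We need all graphs at once, with an arbitrary exponential weight.

\begin{lemma}\label{l:graphs}
Fix $n$ and $A\ge1$. As $g\to\infty$,
\[
 \sum_{\Gamma:\ |V|\ge2}\frac{A^{|E|}}{|\Aut\Gamma|}\,\frac{\prod_vV_{g_v,n_v}}{V_{g,n}}=O(g^{-1/2}),
\]
where $\Gamma$ runs over stable graphs of genus $g$ with $n$ legs.
\end{lemma}

\begin{proof}
In this proof, constants depend on $n$ and $A$. Put $\chi=2g-2+n$ and $\chi_v=2g_v-2+n_v\ge1$, so that $\sum_v\chi_v=\chi$.
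For a graph with $k$ vertices we have $\chi\le k\prod_v\chi_v$, and \eqref{e:vol} gives
\begin{equation}\label{e:A1}
 \frac{\prod_vV_{g_v,n_v}}{V_{g,n}}\le C^k\prod_v(\chi_v/\chi)^{\chi_v}.
\end{equation}

Order the vertices and fix $\chi_1,\dots,\chi_k$. A graph is then obtained by distributing the legs,
choosing the number $h_v\le\chi_v+2$ of half-edges at each vertex, and pairing the half-edges. These choices determine the genera.
The number of pairings is the expectation $\mathbf E\,x^{\sum h_v}$, where $x$ is a standard Gaussian variable.
So the total weight $A^{|E|}/|\Aut\Gamma|$ attached to $(\chi_1,\dots,\chi_k)$ is at most
\begin{equation}\label{e:A2}
 \frac{k^n}{k!}\ \mathbf E\prod_v\sum_{h\le\chi_v+2}\frac{(\sqrt A\,|x|)^h}{h!}.
\end{equation}

Let $s_v=\max(1/k,\chi_v/\chi)^{1/2}\le1$. The sum belonging to $v$ is at most
\[
 s_v^{-\chi_v-2}\,e^{s_v\sqrt A|x|}\le k\,(\chi/\chi_v)^{\chi_v/2}\,e^{s_v\sqrt A|x|}.
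\]
By the Cauchy--Schwarz inequality, $\sum_vs_v\le2\sqrt k$. Also $\mathbf E\,e^{2\sqrt{kA}|x|}\le2e^{2Ak}$ and $k^k/k!\le e^k$.
Hence \eqref{e:A2} is at most $C^k\prod_v(\chi/\chi_v)^{\chi_v/2}$. Combining this with \eqref{e:A1} bounds the sum in the lemma by
\[
 \sum_{k\ge2}C^k\sum_{\chi_1+\dots+\chi_k=\chi}\ \prod_v(\chi_v/\chi)^{\chi_v/2}.
\]

Drop the factor of a largest $\chi_v$. The other $\chi_v$ are at most $\chi/2$, and they determine the one dropped.
We are left with at most $\sum_{k\ge2}k\,C^k\eta^{k-1}$, where
\[
 \eta=\sum_{1\le j\le\chi/2}(j/\chi)^{j/2}\le\chi^{-1/2}\sum_{j\ge1}\sqrt j\;2^{-(j-1)/2}=O(\chi^{-1/2}).\qedhere
\]
\end{proof}

\end{document}
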